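\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Mod $m$ homology spheres with large injectivity radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By work of Calegari--Dunfield and Boston--Ellenberg, a hyperbolic rational homology 3--sphere can have arbitrarily large injectivity radius. We prove that the same is true of $\Z/m$--homology spheres for every $m$, and that the first homology can be prescribed at any finite set of primes. The manifolds are abelian branched covers of surgeries on geodesic links, and they fall into infinitely many commensurability classes.
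\end{abstract}

\maketitle

Cooper \cite[Problem 3.58]{Kirby} asked whether a hyperbolic rational homology $3$--sphere can have arbitrarily large injectivity radius. There are two main results on this question.
\begin{itemize}
\item The answer is yes. Calegari and Dunfield \cite{CD} constructed a tower of examples assuming conjectures in number theory, and Boston and Ellenberg \cite{BE} removed the assumptions by a criterion on pro--$p$ completions.
\item Brock and Dunfield \cite{BD} constructed \emph{integer} homology spheres whose injectivity radius is large on all but an arbitrarily small fraction of the volume. They asked whether it can be large everywhere.
\end{itemize}
The pro--$p$ method has been taken further by Calegari and Emerton \cite{CE} and by Marshall \cite{Marshall}, and Ferrari, Kolpakov and Reid \cite{FKR} used it to find more towers. At every level of such a tower $p$ divides the order of the first homology, and the method does not control the torsion at other primes. We know of no earlier construction, for any prime $p$, of $\F_p$--homology spheres with arbitrarily large injectivity radius. In this note we give one that treats any finite set of primes at once.

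\begin{thm}\label{th:main}
Let $R>0$, let $m$ be a positive integer, and let $A$ be a finite abelian group. There are infinitely many pairwise incommensurable closed orientable hyperbolic $3$--manifolds $X$ with injectivity radius greater than $R$ and
\[
H_1(X,\Z)\cong A\oplus A',
\]
where $A'$ is finite of order prime to $m$.
\end{thm}

Taking $A=0$ gives $\Z/m$--homology spheres. Thus Cooper's question has a positive answer even if every prime factor of $|H_1(X,\Z)|$ is required to exceed a given bound. We do not obtain integer homology spheres, and unlike those of \cite{CD,BE} our manifolds are not constructed as covers of a fixed one.

We start from a manifold of large injectivity radius and correct its homology by surgery on a geodesic link. The surgery creates short geodesics, which we lengthen by passing to an abelian cover branched along two further components of the link. The homology of that cover is controlled by Alexander polynomials at roots of unity, as in Fox \cite{Fox}. To drill the link we modify the metric in wide tubes, following Gromov and Thurston \cite{GT}, and apply the stability theorem of Hamenst\"adt and J\"ackel \cite{HJ}, which extends work of Tian. Their own drilling theorem concerns Margulis tubes, whereas our geodesics are long.

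\medskip
\noindent{\bf Note}\quad All $3$--manifolds are connected and oriented, and $\Z_p$ denotes the $p$--adic integers. The systole of a closed hyperbolic manifold is the length of its shortest closed geodesic, which is twice its injectivity radius. Throughout, $P$ is the set of primes dividing $2m|A|$, and
\[
n=|A|\prod_{p\in P}p,\qquad A=\Z/n_1\oplus\dots\oplus\Z/n_\nu\quad(\nu\geq1,\ n_a\geq 1).
\]
Each $p\in P$ divides $n$ to a higher power than it divides $|A|$. So the homological conclusion of Theorem~\ref{th:main} follows once $H_1(X,\Z/n)\cong A$.
\medskip

We begin with some standard facts about characters. Let $\Gamma$ have a finite presentation on $g$ generators, and let $\psi$ be a character of $\Gamma$ with values in a field. The cocycles $Z^1(\Gamma,\psi)$ form the kernel of the Fox matrix evaluated at $\psi$. So if $\psi\neq1$, then $H^1(\Gamma,\psi)=0$ exactly when some minor of size $g-1$ is nonzero at $\psi$. ``Minor'' will always refer to this size.

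Given a nonzero $\xi\in H^1(\Gamma,\Q)$, scale it to be integral and let $x^\xi$ be the character $\gamma\mapsto x^{\xi(\gamma)}$ with values in $\F_p(x)$. Call $\xi$ \emph{$p$--regular} if $H^1(\Gamma,x^\xi)=0$; the scaling is immaterial. A minor vanishes at $x^\xi$ just when its monomials can be divided into blocks, on each of which $\xi$ is constant and the coefficients sum to zero in $\F_p$. Hence the $p$--regular classes are the complement of a finite union of linear subspaces. If $\dim H^1(\Gamma,\F_p)=1$, then some minor is nonzero at $x=1$, so every nonzero $\xi$ is $p$--regular.

\begin{lem}\label{le:transfer}
Let $\Gamma$ be finitely generated, and let $\Gamma'$ be a normal subgroup whose quotient $Q$ is finite abelian of order prime to $p$. If $H^1(\Gamma,\psi)=0$ for every nontrivial $\psi\colon Q\to\overline{\F}_p^{\times}$, then $H_1(\Gamma',\Z_p)\to H_1(\Gamma,\Z_p)$ is an isomorphism.
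\end{lem}

\begin{proof}
As $|Q|$ is a unit, $H_1(\Gamma',\Z_p)$ is the direct sum of its $Q$--invariants, which map isomorphically to $H_1(\Gamma,\Z_p)$, and a complement. By Shapiro's lemma $H^1(\Gamma',\overline{\F}_p)=\bigoplus_\psi H^1(\Gamma,\psi)$. So the complement is zero modulo $p$, and hence zero.
\end{proof}

We also need Thurston's hyperbolic Dehn surgery theorem \cite{Thurston,DM,NZ}. Let $W$ be a hyperbolic $3$--manifold of finite volume. Fill some of its cusps along classes $a\sigma$, where $\sigma$ is a slope (a primitive class) and $a\geq1$ is the cone order of the core. As these classes all tend to infinity, the filled orbifold $W'$ is eventually hyperbolic with geodesic cores, and it converges geometrically to $W$. This has the following consequences, in which $|\sigma|$ and $\area(T)$ are measured on a cusp cross-section $T$ of $W$.
\begin{itemize}
\item[(D1)] The shapes of the unfilled cusps converge to their shapes in $W$.
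\item[(D2)] The core of the filling of $T$ along $a\sigma$ has length $(1+o(1))\,2\pi\area(T)/(a|\sigma|^2)$.
\item[(D3)] For fixed $R$, eventually every loxodromic element of $\pi_1W'$ of translation length at most $R$ is conjugate either into the image of a filled cusp group, or to the image of a loxodromic element of $\pi_1W$ of translation length at most $R+1$.
\end{itemize}
For (D2), the torus at distance $r$ from a core of length $l$ has meridian $(2\pi/a)\sinh r$ and area $(2\pi/a)\,l\sinh r\cosh r$. For (D3), a closed geodesic of length at most $R$ either lies in a tube about a core or stays in the region which is almost isometric to a fixed compact part of $W$.

Theorem~\ref{th:main} will come from the following criterion.

\begin{prop}\label{pr:main}
Let $c_1,\dots,c_s$ be the components of a link in a closed $3$--manifold $M$, with exterior $E$, boundary tori $T_j$ and meridians $\mu_j$. Suppose that
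\begin{itemize}
\item[(i)] $E$ is hyperbolic, has no closed geodesic of length at most $R+2$, and satisfies $\area(T_i)>R|\mu_i|^2$ for $i=1,2$;
\item[(ii)] there is a homomorphism $\theta\colon H_1(M,\Z/n)\to(\Z/n)^\nu$ such that $\nu$ of the curves $c_3,\dots,c_s$ map to a basis, and some others among them generate $\ker\theta$;
\item[(iii)] no $c_j$ is zero in $H_1(M,\F_2)$, and this space is not the direct sum of two nonzero subspaces whose union contains $c_3,\dots,c_s$.
\end{itemize}
Then there are infinitely many pairwise incommensurable closed hyperbolic $3$--manifolds $X$ with systole greater than $R$ and $H_1(X,\Z/n)\cong A$.
\end{prop}

\begin{proof}
Choose longitudes $\lambda_j$. For slopes $\sigma=(\sigma_3,\dots,\sigma_s)$, let $Y(\sigma)$ be the filling of $E$ along $\mu_1,\mu_2,\sigma_3,\dots,\sigma_s$. The group $H_1(Y(\sigma),\Z/n)$ depends only on $\sigma$ modulo $n$.

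\smallskip
\emph{Step 1: slopes modulo $n$.} Let $K\subset\{3,\dots,s\}$ index the curves that generate $\ker\theta$, and let $E_K$ be their exterior in $M$. Fix $p\in P$, and choose $I\subset K$ so that the $c_j$ with $j\in I$ form a basis for the kernel of $\theta$ on $H_1(M,\F_p)$. Put $\tau_j=\lambda_j$ for $j\in I$ and $\tau_j=\mu_j$ for $j\in K\setminus I$. By the exact sequence of the pair $(M,E_K)$, every $\xi\in H^1(E_K,\F_p)$ satisfies
\[
\sum_{j\in K}\xi(\mu_j)\,c_j=0\quad\text{in }H_1(M,\F_p).
\]
So if $\xi$ kills every $\tau_j$, it kills every $\mu_j$. It is then a class on $M$ which vanishes on $c_j$ for $j\in I$, and therefore factors through $\theta$.

By the Chinese remainder theorem there are slopes $\alpha_j$, for $j\in K$, which reduce modulo each $p\in P$ to the $\tau_j$ chosen for that prime. Let $M'$ be the corresponding filling of $E_K$. We have shown that $\dim H_1(M',\F_p)\leq\nu$ for all $p\in P$. Since $\theta$ vanishes on the filled tori, it induces a surjection $H_1(M',\Z/n)\to(\Z/n)^\nu$, which must be an isomorphism.

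The $\nu$ curves in (ii) therefore form a basis of $H_1(M',\Z/n)$. By Poincar\'e duality their meridians vanish in the $\Z/n$--homology of their exterior in $M'$, and their longitudes form a basis of it. Fill the $a$-th of these curves along $\mu+y_a\lambda$, and fill all remaining components along their meridians. The first homology of the result, with coefficients in $\Z/n$, is $\bigoplus_a\Z/(n,y_a)$. Taking $y_a=1$ and $y_a=n_a$ gives tuples $\alpha$ and $\alpha'$ with
\[
H_1(Y(\alpha),\Z/n)=0,\qquad H_1(Y(\alpha'),\Z/n)\cong A.
\]

\smallskip
\emph{Step 2: linking.} Put $\alpha_1=\mu_1$ and $\alpha_2=\mu_2$, and complete each $\alpha_j$ to a basis $\alpha_j,\beta_j$ of $H_1(T_j,\Z)$. Since $Y(\alpha)$ is an $\F_2$--homology sphere, the $\alpha_j$ form a basis of $H_1(E,\Z)$ localized at $2$. Write $\beta_j=\sum_kl_{jk}\alpha_k$ and $L=(l_{jk})$. For $j\neq k$ the entries $l_{jk}$ and $l_{kj}$ are, up to sign, the linking number of two cores in $Y(\alpha)$. A class $\xi$ on $E$ with coefficients in $\Q$ or $\F_2$ is specified by an arbitrary vector $v=(\xi(\alpha_j))_j$, and then $\xi(\beta_j)=(Lv)_j$.

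Form a graph on $\{1,\dots,s\}$ by joining distinct $j$ and $k$ when $l_{jk}\neq0$. We claim that every set $J\supset\{3,\dots,s\}$ of vertices spans a connected subgraph. Suppose instead that $J=J'\sqcup J''$, with both parts nonempty and no edge between them. View $H^1(M,\F_2)$ as the space of classes on $E$ that kill every $\mu_j$. Such a class $\xi$ has $v_1=v_2=0$, so we may write $\xi=\xi'+\xi''$ with vectors supported on $J'$ and $J''$. Then $\xi'$ vanishes on $T_j$ for $j\in J''$, and $\xi''$ vanishes on $T_j$ for $j\in J'$. Both kill $\mu_1$ and $\mu_2$. It follows that both kill every $\mu_j$. Thus $H^1(M,\F_2)=U'\oplus U''$, where $U'$ annihilates $c_j$ for $j\in J''$ and $U''$ annihilates $c_j$ for $j\in J'$. The dual decomposition of $H_1(M,\F_2)$ contradicts (iii).

\smallskip
\emph{Step 3: generic slopes.} Say that a property of $\sigma$ is \emph{generic} if it holds on a nonempty Zariski open subset of $\mathbb{P}^1(\Q)^{s-2}$. The tuples congruent to a given one modulo $n$ are Zariski dense, and remain so if we discard finitely many slopes on each torus. When $Y(\sigma)$ is a rational homology sphere, let $\xi_1,\xi_2\in H^1(E,\Q)$ be the classes which kill $\sigma_3,\dots,\sigma_s$ and satisfy $\xi_i(\mu_k)=\delta_{ik}$ for $i,k\in\{1,2\}$. We show that the following properties are generic:
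\begin{itemize}
\item[(a)] $Y(\sigma)$ is a rational homology sphere, and both $\xi_1$ and $\xi_2$ are nonzero on every $T_j$;
\item[(b)] $\xi_1$ and $\xi_2$ are $p$--regular for every $p\in P$.
\end{itemize}

Let $\sigma_j$ be proportional to $\alpha_j-z_j\beta_j$, and put $Z=\diag(0,0,z_3,\dots,z_s)$. Then $Y(\sigma)$ is a rational homology sphere when $1-ZL$ is invertible, which is a generic condition. The vector of $\xi_1$ solves $v=e_1+ZLv$. So $\xi_1(\beta_j)$ is a rational function of $z$, with power series
\[
\xi_1(\beta_j)=\sum_{d\geq0}\ \sum_{k_1,\dots,k_d\geq3}l_{jk_1}l_{k_1k_2}\cdots l_{k_d1}\,z_{k_1}\cdots z_{k_d},
\]
where the term for $d=0$ is $l_{j1}$. Let $j\neq1$. By Step 2 there is a path from $j$ to $1$ whose interior vertices are all at least $3$. The terms of lowest degree come from the shortest such paths. A shortest path is determined by its set of vertices, so these terms do not cancel. Thus $\xi_1(\beta_j)\neq0$ generically, while $\xi_1(\mu_1)=1$. The same argument applies to $\xi_2$, which proves (a).

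By density there is a $\sigma\equiv\alpha\pmod n$ satisfying (a). Let $W$ be the exterior of $c_1$ in $Y(\sigma)$. For $p\in P$ we have $\dim H^1(W,\F_p)=1$, so $\xi_1$ is $p$--regular on $W$. Now $W$ is obtained from $E$ by attaching solid tori on which $x^{\xi_1}$ is nontrivial. These solid tori and their boundaries are acyclic for $x^{\xi_1}$, so $\xi_1$ is $p$--regular on $E$ by Mayer--Vietoris. Likewise so is $\xi_2$. Thus (b) holds for one $\sigma$. Since $p$--regularity is Zariski open and the $\xi_i$ are rational functions of $z$, it holds generically.

\smallskip
\emph{Step 4: the cover.} Fix $\sigma\equiv\alpha'\pmod n$ satisfying (a) and (b), and let $E'$ be obtained by filling only $T_3,\dots,T_s$ along $\sigma$. By (i), (D1) and (D3), we can take the slopes so long that $E'$ is hyperbolic, that $\area(T_i)>R|\mu_i|^2$ still holds for $i=1,2$, and that every closed geodesic in $E'$ of length at most $R+1$ is a multiple of a core.

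Rescale $\xi_1$ and $\xi_2$ to be integral. By (a), the integers
\begin{equation}\label{eq:four}
\xi_1(\mu_1),\quad\xi_2(\mu_2),\quad\xi_1(\lambda_2),\quad\xi_2(\lambda_1)
\end{equation}
are nonzero. Evaluate the minors for $\pi_1E$ at the character $x^{\xi_1}y^{\xi_2}$. By (b), for each $p\in P$ there are minors $\Delta_p,\Delta'_p\in\F_p[x^{\pm1},y^{\pm1}]$ with $\Delta_p(x,1)\neq0$ and $\Delta'_p(1,y)\neq0$.

Choose a prime $q_1\notin P$ which divides none of the integers \eqref{eq:four} and does not divide the multiplicative order of any nonzero root of any $\Delta_p(x,1)$. Then choose a prime $q_2\notin P\cup\{q_1\}$ with the same properties relative to the $\Delta'_p(1,y)$, and with $q_2\not\equiv1\pmod{q_1}$. Take $q_2$ so large that the order of each $p\in P$ modulo $q_2$ exceeds $q_1$ times the difference between the highest and lowest powers of $y$ in $\Delta_p$. We claim that
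\begin{equation}\label{eq:vanish}
H^1(\pi_1E,\zeta_1^{\xi_1}\zeta_2^{\xi_2})=0
\end{equation}
whenever $p\in P$, each $\zeta_i\in\overline{\F}_p^{\times}$ has order a power of $q_i$, and $(\zeta_1,\zeta_2)\neq(1,1)$.

If $\zeta_1=1$, then $\Delta'_p(1,\zeta_2)\neq0$. If $\zeta_1\neq1$, then $\Delta_p(\zeta_1,1)\neq0$. This settles the case $\zeta_2=1$, and shows that $\Delta_p(\zeta_1,y)$ is a nonzero Laurent polynomial over $\F_p(\zeta_1)$. The degree of $\F_p(\zeta_1)$ is a power of $q_1$ times a divisor of $q_1-1$, while the order $f$ of $p$ modulo $q_2$ is prime to $q_1$. Hence any $\zeta_2\neq1$ has degree at least $f/q_1$ over $\F_p(\zeta_1)$. This is too large for it to be a root of $\Delta_p(\zeta_1,y)$, which proves \eqref{eq:vanish}.

By Dirichlet's approximation theorem there are powers $a_1$ of $q_1$ and $a_2$ of $q_2$ tending to infinity with $a_1/a_2\to1$. Let $O$ be the filling of $E'$ along $a_1\mu_1$ and $a_2\mu_2$, which is eventually a closed hyperbolic orbifold. Let
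\[
\chi=(\xi_1,\xi_2)\colon\pi_1O\longrightarrow\Z/a_1\times\Z/a_2 .
\]
This map sends $\mu_i$ to a generator of the $i$-th factor. So it is surjective, and its kernel is torsion-free. Let $X$ be the corresponding manifold cover of $O$.

Since $\pi_1O$ is a quotient of $\pi_1E$, the vanishing \eqref{eq:vanish} holds for $\pi_1O$ as well. The $a_i$ are units in $\Z_p$, so Lemma~\ref{le:transfer} gives
\[
H_1(X,\Z_p)\cong H_1(\pi_1O,\Z_p)\cong H_1(Y(\sigma),\Z_p)\qquad(p\in P).
\]
Hence $H_1(X,\Z/n)\cong A$.

Now let $\gamma\in\pi_1O$ be loxodromic, of translation length at most $R$. We show that $\chi(\gamma)\neq0$ once the $a_i$ are large. By (D3) there are two cases.

In the first, $\gamma$ is conjugate to the image of one of finitely many nontrivial powers of the cores of $E'$. By (a), $\xi_1$ is nonzero on each of these, and so it is nonzero modulo $a_1$ for large $a_1$.

In the second, $\gamma$ is conjugate to $\mu_1^u\lambda_1^w$ or $\mu_2^u\lambda_2^w$ with $w\neq0$, say the former. If $\chi(\gamma)=0$, then $a_2$ divides $w\,\xi_2(\lambda_1)$, and hence divides $w$. By (D2) the translation length of $\gamma$ is then at least
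\[
(1+o(1))\,2\pi\,\frac{a_2}{a_1}\,\frac{\area(T_1)}{|\mu_1|^2}>R,
\]
a contradiction. So $X$ has systole greater than $R$.

Finally, the invariant trace field of $O$ contains $\cos(2\pi/a_1)$, so its degree is unbounded. This field is a commensurability invariant \cite[Section 3.3]{MR}, so the manifolds $X$ lie in infinitely many commensurability classes.
\end{proof}

It remains to find links satisfying the hypotheses of Proposition~\ref{pr:main}. For (i) we use the following special case of the theorem of Hamenst\"adt and J\"ackel. Here the thick and thin parts are defined by a fixed Margulis constant.

\begin{thm}[{\cite[Theorem 2]{HJ}}]\label{th:HJ}
For $\delta\in(0,2)$ and $b>1$ there are $\varepsilon_0,C>0$ with the following property. Let $\varepsilon\leq\varepsilon_0$, and let $\bar g$ be a complete metric of finite volume on a $3$--manifold $E$. Suppose that its sectional curvatures lie in $[-1-\varepsilon,-1+\varepsilon]$ and equal $-1$ near the thin part, that $|\nabla\Ric|\leq1$, and that for every $x\in E$
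\begin{equation}\label{eq:HJ}
e^{b\,d(x,E_{\rm thick})}\int_Ee^{-(2-\delta)d(x,y)}\,|\Ric+2\bar g|^2(y)\,d\vol(y)\leq\varepsilon^2 .
\end{equation}
Then $E$ has a hyperbolic metric $g$ with $|g-\bar g|\leq C\varepsilon^{1/2}$ everywhere.
\end{thm}

Since $\delta$ and $b-1$ can be as small as we like, the theorem lets us drill very long geodesics, provided the volume is at most exponential in the tube radius.

\begin{lem}\label{le:drill}
Fix $R>0$ and $\kappa\geq1$, and let $\rho$ be sufficiently large. Let $M$ be a closed hyperbolic $3$--manifold with systole at least $\rho$ and volume at most $e^{\kappa\rho}$. Let $c_1,\dots,c_s$ be simple closed geodesics with disjoint embedded tubes of radius $\rho$. Then their exterior $E$ satisfies condition {\rm(i)} of Proposition~\ref{pr:main}.
\end{lem}

\begin{proof}
In each tube the metric is $dr^2+\sinh^2r\,d\phi^2+\cosh^2r\,dz^2$. Fix a smooth cutoff $h$ with $h(t)=0$ for $t\leq-1$ and $h(t)=1$ for $t\geq0$. Define $\bar g$ on $E$ by replacing each punctured tube with
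\[
dr^2+\tfrac14\big(e^r-h(r-\tfrac\rho2)e^{-r}\big)^2d\phi^2+\tfrac14\big(e^r+h(r-\tfrac\rho2)e^{-r}\big)^2dz^2,\qquad-\infty<r<\rho .
\]
This is the old metric for $r\geq\rho/2$ and a hyperbolic cusp for $r\leq\rho/2-1$. On the union $\Sigma$ of the shells in between, the sectional curvatures are $-1+O(e^{-\rho})$ and $|\nabla\Ric|=O(e^{-\rho})$. Also $\vol(\Sigma)\leq2e^{\kappa\rho}$.

\emph{Every essential loop of $\bar g$--length less than $\rho/2$ lies in a tube.} This is clear if the loop meets the region $r\leq\rho/2$. Otherwise it is a loop in $M$ shorter than the systole, so it lifts to $\HH^3$. The lift lies in a ball of radius $\rho/2$ which misses the preimage of the link, so the loop is null-homotopic in $E$.

The shortest essential loop on the torus at radius $r$ has length comparable to $e^r$. So the thin part lies in the region $r\leq r_0$ for an absolute constant $r_0$, and $\bar g$ is hyperbolic there.

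We check \eqref{eq:HJ} with $\delta=1/(6\kappa)$ and $b=1+\delta$. Given $x$, put $d=-r(x)$ if $x$ lies in a tube and $r(x)<0$, and $d=0$ otherwise. Then $d(x,E_{\rm thick})\leq d+O(1)$ and $d(x,\Sigma)\geq d$. If $d>0$, the powers $\mu^k$ of the meridian with $|k|\leq e^d$ move a lift of $x$ by at most $\pi$. So each point of the ball $B(x,t)$ has at least $e^d$ preimages in a ball of radius $t+\pi$ in the universal cover. Volume comparison now gives, for all $x$ and large $\rho$,
\[
\vol B(x,t)=O\big(e^{-d+(2+\delta)t}\big).
\]
Take the geometric mean of this bound and the bound on $\vol(\Sigma)$, with weights $1-3\delta$ and $3\delta$. We get
\[
V(t):=\vol\big(B(x,t)\cap\Sigma\big)=O\big(e^{\rho/2}\,e^{-(1-3\delta)d}\,e^{(2-5\delta)t}\big),
\]
and $V(t)=0$ for $t<d$. Therefore
\[
\int_\Sigma e^{-(2-\delta)d(x,y)}\,d\vol(y)=(2-\delta)\int_d^\infty e^{-(2-\delta)t}\,V(t)\,dt=O\big(e^{\rho/2}e^{-(1+\delta)d}\big),
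\]
with a constant depending only on $\kappa$. Since $|\Ric+2\bar g|^2$ is $O(e^{-2\rho})$ on $\Sigma$ and zero elsewhere, the left side of \eqref{eq:HJ} is $O(e^{-3\rho/2})$. So Theorem~\ref{th:HJ} applies with $\varepsilon=e^{-\rho/2}$, and gives a hyperbolic metric $g$ which is $2$--bilipschitz to $\bar g$.

By the statement in italics, $g$ has no closed geodesic shorter than $\rho/4$. Each $c_j$ has length at least $\rho$. So on a cusp torus of $\bar g$, every class which is not a multiple of $\mu_j$ is at least $\rho/2\pi$ times as long as $\mu_j$. Comparing based loops far out in the cusp shows that for $g$ this ratio is at least $\rho/8\pi$. The area of a planar lattice is at least $\sqrt3/2$ times the product of its successive minima. Hence $\area(T_j)>R|\mu_j|^2$ for large $\rho$.
\end{proof}

We now construct geodesics which have wide tubes and prescribed homology classes. They will run along far-apart lines in a large $3$--torus to which $M$ maps.

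\begin{lem}\label{le:link}
There is a constant $\kappa\geq1$ such that, for arbitrarily large $\rho$, there exist $M$ and $c_1,\dots,c_s$ as in Lemma~\ref{le:drill} which satisfy conditions {\rm(ii)} and {\rm(iii)} of Proposition~\ref{pr:main}.
\end{lem}

\begin{proof}
Let $N_0$ be a closed hyperbolic surface bundle with first Betti number at least $3+\nu$. For instance, take the mapping torus of a pseudo-Anosov map acting trivially on the homology of a surface of large genus \cite{Th88,Otal}. Put $\Gamma=\pi_1N_0$. Fibered classes form an open cone, so there is a surjection
\[
(\eta,\theta)\colon\Gamma\longrightarrow\Z^3\times\Z^\nu
\]
for which the three coordinates $\eta_i$ of $\eta$ are fibered classes. Fix a finite symmetric generating set of $\Gamma$ containing elements $t_i$ with $\eta(t_i)=e_i$. Let $B\geq1$ bound all the $|\eta_i|$ on the generators.

The construction depends on a large prime $\ell$. Constants will be independent of $\ell$, and a quantity is called \emph{moderate} if it is bounded by a constant power of $\ell$.

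\smallskip
\emph{Step 1: a congruence cover.} Represent the generators of $\Gamma$ by matrices in $\SL_2$ of a number field \cite[Section 3.2]{MR}. Take $\ell$ to split completely in this field, and let $\Pi$ be the kernel of the reduction $\Gamma\to G=\PSL_2(\F_\ell)$ at a prime over $\ell$.

Every nontrivial element of $\Pi$ has word length at least $c\log\ell$, for some $c>0$, by the argument of Margulis \cite{Margulis}. Indeed, if $\gamma\in\Pi\setminus\{1\}$ has length $k$, then clearing denominators in a nonzero entry of $\gamma\mp1$ gives a nonzero algebraic integer whose norm is divisible by $\ell$ and at most $C^k$. Since $\Pi$ is normal, $N=\HH^3/\Pi$ has systole at least a constant times $\log\ell$.

Fix a free subgroup of rank two in $[\Gamma,\Gamma]$. For large $\ell$ the bound on word length shows that its image in $G$ is not metabelian and has more than $60$ elements. By Dickson's classification of the subgroups of $G$, this image is all of $G$. So each element of $G$ is represented by a word of moderate length in $[\Gamma,\Gamma]$. It follows that $(\eta,\theta)$ is surjective on $\Pi$, and that each standard basis vector is the image of an element of $\Pi$ of moderate length. By Schreier's lemma, $\Pi$ is generated by a moderate number of elements of moderate length.

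\smallskip
\emph{Step 2: the homology classes.} Let $H=H_1(N,\Z/n)$, on which $\eta$ and $\theta$ are defined modulo $n$. Choose $h_1,h_2,h_3\in H$ with $\eta(h_i)=e_i$ and $\theta(h_i)=0$. Choose a moderate number of generators $u_1,u_2,\dots$ for the kernel of $\eta$ on $H$, such that $\theta(u_a)=e_a$ for $a\leq\nu$ and $\theta(u_a)=0$ for $a>\nu$. Put $f_1=f_2=h_1$, and let $f_3,\dots,f_s$ list all the $h_i$ and all the $h_i+u_a$.

These classes have the properties required in (ii) and (iii). The $h_1+u_a$ with $a\leq\nu$ map to a basis under $\theta$. The $h_i$ and the $h_i+u_a$ with $a>\nu$ generate $\ker\theta$. No $f_j$ is zero modulo $2$, because $\eta(f_j)$ is a basis vector. Suppose that $H/2H=V\oplus V'$, with each of $f_3,\dots,f_s$ in $V$ or $V'$. If $u_a\not\equiv0\pmod2$ and $i\neq i'$, then the four classes
\[
h_i,\quad h_i+u_a,\quad h_{i'},\quad h_{i'}+u_a
\]
satisfy exactly one linear relation modulo $2$, and it involves all of them. So they lie in the same summand. Since $u_1\not\equiv0\pmod 2$, it follows that $f_3,\dots,f_s$ all lie in one summand. They span, so the other summand is zero. All these properties persist if each $f_j$ is multiplied by a unit of $\Z/n$.

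Define $i(j)$ by $\eta(f_j)=e_{i(j)}$. By Step 1, $f_j$ is represented by a word $\gamma_j\in\Pi$ of moderate length. Multiplying by $n$-th powers of suitable elements of $\Pi$, we may assume that $\eta(\gamma_j)=e_{i(j)}$ holds in $\Z^3$, the length remaining moderate. Let $D$ be $B$ times the greatest length of a $\gamma_j$, and put
\[
S=2D+\ell,\qquad\omega=n|G|.
\]

\smallskip
\emph{Step 3: the manifold $M$.} We choose moderate primes $k_1,k_2,k_3\notin P$, each greater than $sS+\omega+\omega^2D$, and put
\[
\Lambda=\{\gamma\in\Pi: k_i\mid\eta_i(\gamma)\text{ for }i=1,2,3\},\qquad M=\HH^3/\Lambda .
\]
Thus $M$ is obtained from $N$ by three successive cyclic covers. Suppose that the primes before $k_i$ have been chosen. On the cover constructed so far, $\eta_i$ is a primitive fibered class whose fiber has moderate genus. By the Wang sequence, for $1\neq\zeta\in\overline{\F}_p^\times$ the character $\zeta^{\eta_i}$ has vanishing $H^1$ unless $\zeta^{\pm1}$ is an eigenvalue of the monodromy on the mod $p$ cohomology of the fiber. We take $k_i$ different from the orders of these eigenvalues, for every $p\in P$. This excludes a moderate number of primes, so by Chebyshev's bound $k_i$ can be taken moderate.

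By Lemma~\ref{le:transfer}, the covering map identifies $H_1(M,\Z/n)$ with $H$. The volume of $M$ is moderate, and its systole is at least that of $N$.

\smallskip
\emph{Step 4: the curves.} Fix $j$, and write $i=i(j)$ and $t=t_i$. The element $t^\omega$ is an $n$-th power in $\Pi$, so it lies in the kernel of $\Pi\to H$. This kernel is normal in $\Gamma$. Hence the word $\hat\gamma_j$, obtained from $\gamma_j$ by inserting $t^\omega$ before every letter, still lies in $\Pi$ and represents $f_j$. Let $k\in[0,\omega)$ be the residue of $k_i$ modulo $\omega$. Our lower bound on $k_i$ ensures that there is an integer $k'\geq0$ for which
\[
w_j=\hat\gamma_j^{\,k}\,t^{\omega k'}\quad\text{satisfies}\quad\eta(w_j)=k_ie_i .
\]
Then $w_j$ lies in $\Lambda$ and represents $k_if_j$, which is a unit multiple of $f_j$.

Choose $y_j\in\Pi$ with $\eta(y_j)=(jS,jS,jS)$, and put $v_j=y_jw_jy_j^{-1}\in\Lambda$. Let $W_j$ be the bi-infinite path in the Cayley graph of $\Gamma$ which passes through $y_j$ and reads $w_j$ periodically. It is invariant under $v_j$ and has two properties.
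\begin{itemize}
\item[(W1)] For $i'\neq i$, the coordinate $\eta_{i'}$ stays within $D$ of $jS$ along $W_j$.
\item[(W2)] Along any subpath of length $q$, the coordinate $\eta_i$ increases by at least $q/2-B-1$.
\end{itemize}
Property (W1) holds because $\eta_{i'}$ kills both $t$ and $\gamma_j$. For (W2), all but at most $1+q/\omega$ of the letters in the subpath are equal to $t$, and $\omega\geq2(B+1)$ for large $\ell$. By (W2) the $W_j$ are quasigeodesics with constants independent of $j$ and $\ell$. Let $c_j$ be the closed geodesic in $M$ corresponding to $v_j$.

\smallskip
\emph{Step 5: the tubes.} We claim that there is a constant $c'>0$ with the following property. If $g\in\Lambda$, and vertices $u\in W_j$ and $u'\in W_{j'}$ satisfy
\[
d:=d(u,gu')\leq c'\log\ell
\]
in the word metric, then $j=j'$ and $g\in\langle v_j\rangle$.

Let $i'$ be any index different from $i(j)$ and $i(j')$. For large $\ell$ we have $Bd<\ell$, so (W1) gives
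\[
|(j-j')S-\eta_{i'}(g)|\leq2D+Bd<S .
\]
But $\eta_{i'}(g)$ is a multiple of $k_{i'}>sS$. So $\eta_{i'}(g)=0$ and $j=j'$. This argument now applies to both indices $i'\neq i(j)$, and shows that $\eta(g)=z\,\eta(v_j)$ for an integer $z$.

Replacing $g$ by $gv_j^{-z}$ and $u'$ by $v_j^zu'$, we may assume that $\eta(g)=0$. Then $|\eta_{i(j)}(u)-\eta_{i(j)}(u')|\leq Bd$. By (W2), the subpath of $W_j$ between $u$ and $u'$ has length at most $2(Bd+B+1)$. So the element $u'^{-1}gu'$ of $\Pi$ has word length at most $d+2(Bd+B+1)$. This is less than $c\log\ell$ when $c'$ is small and $\ell$ is large. Hence $g=1$, which proves the claim.

The orbit map $\Gamma\to\HH^3$ is a quasi-isometry. By the Morse lemma, the image of $W_j$ lies within bounded Hausdorff distance of the axis of $v_j$. The claim therefore shows that the axes of the elements $gv_jg^{-1}$, for distinct pairs $(j,g\langle v_j\rangle)$ with $g\in\Lambda$, are more than $2\rho$ apart, where $\rho$ is a positive constant times $\log\ell$. So the $c_j$ are simple and have disjoint embedded tubes of radius $\rho$. After decreasing the constant, $M$ also has systole at least $\rho$. Its volume is moderate, hence at most $e^{\kappa\rho}$ for a constant $\kappa$. Finally, $c_j$ represents a unit multiple of $f_j$, so (ii) and (iii) hold by Step 2.
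\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take $M$ and its link from Lemma~\ref{le:link}, with $\rho$ so large that Lemma~\ref{le:drill} applies with $2R$ in place of $R$. Proposition~\ref{pr:main} then gives infinitely many pairwise incommensurable manifolds $X$ with systole greater than $2R$ and $H_1(X,\Z/n)\cong A$.
\end{proof}

\begin{rem}
We have not been able to remove the summand $A'$, so the question of Brock and Dunfield remains open. In the proof of Proposition~\ref{pr:main} we arrange that Alexander polynomials do not vanish at certain roots of unity modulo finitely many primes. To produce an integer homology sphere in this way one would need their values there to be units. It would also be interesting to know whether Theorem~\ref{th:main} has a counterpart for towers: is there a closed hyperbolic $3$--manifold with a tower of covers of unbounded injectivity radius, all of which are $\F_2$--homology spheres?
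\end{rem}

\end{document}
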